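\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\def\p{\partial}
\def\Ric{{\rm Ric}}
\def\gr{{\rm gr}\,}
\def\vol{{\rm vol}}
\def\ddb{\sqrt{-1}\p\bar\p}
\def\hw{\widehat\omega}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}\par\nopagebreak\smallskip}

\begin{document}

\title{The Sharp Blow-Up Constant for Scalar Curvature at Finite Time Singularities of the K\"ahler-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\liminf_{t\to T}(T-t)\max R\geqslant 2-\sqrt2$ at every finite time singularity of the K\"ahler-Ricci flow on a closed manifold. The constant is optimal in each complex dimension $n\geqslant2$. If the lower limit is at most $3/5$, the flow undoes the blow-up of a manifold along a smooth center of codimension two.
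\end{abstract}

\section{Introduction}

Let $X$ be a closed connected K\"ahler manifold of complex dimension $n$. We consider a maximal solution of
\begin{equation}\label{krf}
\frac{\p\omega_t}{\p t}=-\Ric(\omega_t),\qquad t\in[0,T),\quad T<\infty,
\end{equation}
starting from any K\"ahler metric, and write $R={\rm tr}_{\omega_t}\Ric(\omega_t)$.

Z.~Zhang \cite{zz} proved that $R$ is unbounded, and that $R\leqslant C(T-t)^{-2}$ when the limiting class is semi-ample. Jian and Song \cite{js1} recently obtained the optimal upper bound $R\leqslant C(T-t)^{-1}$ in general. Here we give the optimal form of the blow-up statement.

\begin{theorem}\label{th1}
Every flow (\ref{krf}) satisfies
$$\liminf_{t\to T}\,(T-t)\max_XR(\cdot,t)\geqslant 2-\sqrt2 .$$
For each $n\geqslant2$ there is a flow for which $(T-t)\max_XR\to2-\sqrt2$.
\end{theorem}

So a flow continues past a time $T$ as soon as $R\leqslant\lambda/(T-t)$ along one sequence of times tending to $T$, with $\lambda<2-\sqrt2$. By rescaling, the same constant works for the flow $\p_t\omega=-\Ric(\omega)-\omega$ used in \cite{zz}.

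By Hacon and Xie \cite[Theorem 1.4]{hx}, the limiting class is $\Phi^*[\omega_Y]$, where
$$\Phi:X\longrightarrow Y$$
is a holomorphic map with connected fibers onto a normal K\"ahler space $(Y,\omega_Y)$. Some fiber has positive dimension, and $\Phi$ is bimeromorphic unless the volume tends to zero. The lower bound holds near each such fiber, and it is rigid.

\begin{theorem}\label{th2}
Suppose the volume does not tend to zero. Let $F$ be a fiber of $\Phi$ of positive dimension, let $U$ be a neighborhood of $F$, and put $\lambda_U=\liminf_{t\to T}(T-t)\sup_UR$. Then $\lambda_U\geqslant2-\sqrt2$. If $\lambda_U\leqslant3/5$, then near $\Phi(F)$ the space $Y$ is smooth and $\Phi$ is the blow-up of a submanifold of codimension two.
\end{theorem}

\begin{remark}
Collins and Tosatti \cite{ct} localized Zhang's blow-up theorem to the null locus. If the full curvature tensor is of Type I, a lower bound $c/(T-t)$ with an unspecified $c$ follows from Enders, M\"uller and Topping \cite{emt}. J.~Zhang \cite{jz} proved a gap for smooth K\"ahler-Ricci shrinkers, with an ineffective constant depending on $n$. For $n=2$ our results follow from the work of Conlon, Hallgren and Ma \cite{chm}.
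\end{remark}

In higher dimensions the limiting shrinker can be singular, and the inequality $\sup R\geqslant2-\sqrt2$ is false for singular shrinkers (Section \ref{sec:rem}). So the smoothness of $X$ has to be used. Section \ref{sec:tan} compares anticanonical sections near $F$ with those on the limit. Section \ref{sec:bp} gives a numerical obstruction to base points of $-K_X$. In Section \ref{sec:pf} we combine them to show that small scalar curvature forces an anticanonical pencil without base points, and the constant is computed from this pencil.

\section{Sections on the Tangent Flow}\label{sec:tan}

We work in the setting of Theorem \ref{th2}. Put $\tau=T-t$, $s=-\log\tau$, $\hw_s=\tau^{-1}\omega_t$, and fix $x_0\in F$. The anticanonical sheaf, of $X$ or of a limit space, is denoted by $L$. Near $F$ it is positive. Let $P_k$ be the space of germs along $F$ of holomorphic sections of $L^k$, and let $P=\bigoplus_{k\geqslant0}P_k$. Then $P_0$ is the local ring of $Y$ at $\Phi(F)$, with maximal ideal $\mathfrak m$. All valuations are quasi-monomial, and $A(v)$ is the log discrepancy. A valuation {\it at $q$} is one whose center contains $q$.

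\step{Known Results}

Jian and Song \cite{js1,js2} prove
\begin{equation}\label{js}
|R|\leqslant\frac C\tau,\quad C\omega_t\geqslant\Phi^*\omega_Y,\quad{\rm diam}_tF\leqslant C\sqrt\tau,\quad{\rm dist}_t\leqslant{\rm dist}_{t'}+C\sqrt{t'-t}
\end{equation}
for $t<t'$. The metrics $\hw_s$ satisfy a uniform Sobolev inequality. By \cite[Theorem 1.3]{js2}, which builds on \cite{bam}, every sequence $s_i\to\infty$ has a subsequence along which the flows $(X,\hw_{s_i+s},x_0)$ converge to the flow generated by a singular shrinker $(M,\omega,f)$. The convergence is in the pointed Gromov-Hausdorff sense, volumes converge, and it is smooth on the regular part. The singular set has Minkowski codimension at least four. On $M_{reg}$,
$$\Ric+\ddb f=\omega,\qquad R+|\p f|^2=f,\qquad 0\leqslant R\leqslant C.$$

Hallgren and J.~Zhang \cite{hz} prove that $M$ is a normal klt variety and a polarized Fano fibration, and that $\omega$ has locally bounded potentials. We use this in the following form. The function $f$ is proper, $\zeta=\frac12\nabla f$ is complete, and $J\zeta$ generates a compact torus $\mathbb T$ of holomorphic isometries. The metric $|\cdot|$ on $L$ given by $\omega^n$ is locally bounded. Call the $\mathbb T$-eigensections of $L^k$ {\it homogeneous}, and let $Q_k$ be their span. Then $Q=\bigoplus_{k\geqslant0} Q_k$ is a finitely generated normal domain and $M={\rm Proj}\,Q$. The {\it degree} $d(\sigma)\in\mathbb R$ of a homogeneous section is defined by
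\begin{equation}\label{deg}
\zeta\log|\sigma|^2=d(\sigma)-kR .
\end{equation}
Nonconstant homogeneous functions have positive degree.

Up to a constant, $e^{-f}$ is the limit on $M_{reg}$ of the densities of a fixed conjugate heat flow based at $(x_0,T)$. These densities have a Gaussian upper bound \cite[Sections 2 and 4]{js2}, and $\sqrt f$ is uniformly Lipschitz. Averaging the densities over balls whose radii tend to zero slowly enough, we get continuous functions $f_s\geqslant C^{-1}{\rm dist}^2_{\hw_s}(x_0,\cdot)-C$ which converge locally uniformly to $f$ along every convergent sequence.

\step{Stability of the Limit}

Let $\lambda=\sup_{M_{reg}}R$ and $\vol=\omega^n/((2\pi)^nn!)$. A sum over a graded space means a sum over a homogeneous basis. Part (2) below is weighted K-semistability. Its proof adapts Berman's method \cite{ber}; for smooth shrinkers see \cite{ez}.

\begin{lemma}\label{lim}
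\begin{enumerate}
\item[(1)] All degrees are nonnegative. For $t>0$,
$$W(t):=\lim_{k\to\infty}k^{-n}\sum_{Q_{\lfloor tk\rfloor}}e^{-d/k}=t^n\int_Me^{-tf}\vol .$$
The function $W$ is log-concave and $W'(1)=0$.
\item[(2)] For a $\mathbb T$-invariant divisorial valuation $v$, let $\phi_v(x)$ be the upper limit of $k^{-n}W(1)^{-1}\sum e^{-d/k}$, summed over $\{\sigma\in Q_k:v(\sigma)\geqslant kx\}$. Then $\int_0^\infty\phi_v\leqslant A(v)$.
\item[(3)] Given $\epsilon,\Lambda>0$, for all large $k$,
\begin{equation}\label{stab}
\sum_ae^{-d(\sigma_a)/k}\,v(\sigma_a)\leqslant(1+\epsilon)\,k^{n+1}W(1)A(v)
\end{equation}
for all such $v$ and all linearly independent homogeneous $\sigma_a\in Q_k$ of degree at most $\Lambda k$.
\item[(4)] For some $m>0$, the sheaf $L^m$ is a line bundle generated by homogeneous sections of degree at most $\lambda m$.
\item[(5)] All degrees lie in a countable set that does not depend on $M$.
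\end{enumerate}
\end{lemma}

\begin{proof}
(1) For homogeneous $\sigma\in Q_k$, the measure $u=|\sigma|^2e^{-(k+1)f}\vol$ satisfies
$$\mathcal L_\zeta u=\big(d(\sigma)+n-(k+1)f\big)u,\qquad\text{while}\qquad \max(0,f-C)\leqslant\zeta f\leqslant f.$$
So $u$ has finite mass, which we normalize to one. The flow of $\zeta$ preserves total mass, so $\int fu=(d+n)/(k+1)$. Applied to powers of $\sigma$ this gives $d\geqslant0$. For $\sigma=1$ it gives $\int(f-n)e^{-f}\vol=0$. Flowing forward or backward for a short time shows that the $u$-mass of $\{|f-d/k|>\epsilon(1+d/k)\}$ is at most $e^{-c(\epsilon)(k+d)}$ for large $k$.

Take a homogeneous orthonormal basis $\sigma_a$, with measures $u_a$. The density of $k^{-n}\sum u_a$ with respect to $\vol$ is uniformly bounded, by Moser iteration. It tends to $1$ on $M_{reg}$ by the usual peak section construction, since the metric $e^{-f}|\cdot|^2$ on $L$ has curvature $\omega$ and $M_{reg}$ carries a complete K\"ahler metric. The Hilbert function of $Q$ grows polynomially, so the formula for $W$ and the identity $W'(1)=0$ follow.

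Now take an Okounkov body $\Delta\subset\mathbb R^n$ of $Q$ whose first coordinates are the $\mathbb T$-characters. It is convex, possibly unbounded, and $d$ is a linear function on the cone over $\Delta$, proper on $\Delta$. We have $W(t)=\int_{t\Delta}e^{-d}$, which is log-concave by Pr\'ekopa's theorem.

(2) We may take $v={\rm ord}_E$ and choose the orthonormal basis compatible with $v$. Let $\varphi_x$ be the upper semicontinuous regularization of
$$\limsup_k\frac1k\log\sum_{v(\sigma_a)\geqslant kx}|\sigma_a|^2e^{-kf}.$$
It is nonpositive and $\omega$-plurisubharmonic (or $-\infty$), and $\varphi_0=0$. Put $\mu=W(1)^{-1}e^{-f}\vol$. The estimates above and Fatou's lemma give $\phi_v(x)\leqslant\mu\{\varphi_x=0\}$.

Let $x$ run over a finite set containing $0$. For $r\geqslant0$ put $\chi_r=\max_x(\varphi_x+rx)$ and $G(r)=-\log\int e^{-\chi_r}d\mu$. On an invariant affine open subset of $M_{reg}$, holomorphic functions in $L^2(e^{-\chi_r}\mu)$ extend to $M$, and the invariant ones are constant. Hence $e^{G(r)}$ is the squared norm of the functional that averages over a fixed $\mathbb T$-orbit. By Berndtsson's positivity theorem \cite{bo}, $G$ is convex.

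Near a general point of $E=\{z=0\}$ we have $\mu\geqslant c|z|^{2A(v)-2}dV$, and the Schwarz lemma gives $\varphi_x\leqslant x\log|z|^2+C$. Integrating over $|z|^2<e^{-r}$ gives $G(r)\leqslant A(v)r+C$. Since $G(0)=0$, convexity improves this to $G(r)\leqslant A(v)r$. But $\chi_r\geqslant rg$, where $g=\max\{x:\varphi_x=0\}$. Letting $r\to0$ we get $\int g\,d\mu\leqslant A(v)$. Refining the finite set proves (2).

(3) This is the argument of Blum and Jonsson \cite{bj}. The concave transform $G_v\geqslant0$ of $v$ on $\Delta$ satisfies $\int_\Delta G_ve^{-d}\leqslant W(1)A(v)$ by (2). The left side of (\ref{stab}), divided by $k^{n+1}$, is at most the Riemann sum of $G_ve^{-d}$ over the points of $k^{-1}\mathbb Z^n$ in $\Delta\cap\{d\leqslant\Lambda\}$. On this convex body, nonnegative concave functions of integral one are uniformly bounded, and they are equi-Lipschitz on compact subsets of the interior. So their Riemann sums converge uniformly.

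(4) Let $p$ be a fixed point of $\mathbb T$, and let $\sigma\in Q_m$ be a homogeneous local generator of $L^m$ at $p$. Then $\log|\sigma|^2$ is bounded near $p$, and regular orbits of $\zeta$ stay near $p$ for arbitrarily long times. Integrating (\ref{deg}) along them gives $d(\sigma)\leqslant\lambda m$. Every orbit closure contains a fixed point, so these sections have no common zero. Take finitely many of them and pass to suitable powers.

(5) A rational vector $\eta$ in the Reeb cone defines a valuation $v$ with $v(\sigma)=\langle\alpha,\eta\rangle+kA(v)$, where $\alpha$ is the character of $\sigma\in Q_k$. By (2), the $e^{-d}$-weighted barycenter of the characters is nonpositive on the Reeb cone. It vanishes at the interior point $\zeta$, because $W'(1)=0$. So it is zero. Thus $\zeta$ is the unique critical point of a strictly convex function, namely the Laplace transform of the limiting distribution of characters. This function is determined by the multigraded Hilbert series of $Q$, and there are only countably many such series.
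\end{proof}

\step{Lifting Sections}

\begin{lemma}\label{lift}
Along a sequence converging to $M$, every homogeneous $\sigma\in Q_k$ is a limit of uniformly bounded holomorphic sections of $L^k$ on $\{f_{s_i}<\Lambda\}$, for any fixed $\Lambda$.
\end{lemma}

\begin{proof}
Work on the preimage of a small Stein neighborhood of $\Phi(F)$. There we can solve $\ddb\psi_0=\omega_0-T\Ric(\omega_0)$, and we define $\psi_t$ by $\p_t\psi=-\tau R$. Then $\ddb\psi_t=\omega_t-\tau\Ric(\omega_t)$. By (\ref{js}), $|\psi_t-\psi_T|\leqslant C\tau$ and $\tau\log(\omega_t^n/\omega_0^n)\to0$, so the limit $\psi_T$ is plurisubharmonic. For $N\geqslant k+1$, the weight $N\psi_t/\tau$ differs by a bounded function from $(k+1)\psi_t/\tau+(N-k-1)\psi_T/\tau$. The latter weight gives $L^{k+1}$ curvature at least $\hw_s$. So H\"ormander's estimate holds for $L^k$ in the norm $\int|\cdot|^2e^{-N\psi_t/\tau}\hw_s^n$, uniformly in $s$.

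The cone ${\rm Spec}\,Q$ is klt. By Braun's theorem \cite{br} its regular part has finite fundamental group, and this group surjects onto $\pi_1(M_{reg})$. Take $N$ divisible by the order of $\pi_1(M_{reg})$. The curvature of the metric $e^{-\psi_t/\tau}$ on the trivial bundle converges to $\ddb f$. So, up to gauge, its connection converges on $M_{reg}$ to that of $e^{-f}$ twisted by a flat connection. The twist disappears in the $N$-th power.

Now cut off $\sigma$ and the function $1$ near infinity and near the singular set, transplant them, and solve $\bar\p$. This gives holomorphic sections $\sigma_i$ and functions $h_i$ of bounded weighted $L^2$ norm, which converge to $\sigma$ and $1$ in the same gauge. Their weighted pointwise norms are locally bounded by Moser iteration.

We also need a gradient bound for $h=h_i$. Rescale the flow so that $\tau=1$ at the time $s_i$, and use the metric $e^{-N\psi_t}$ and its Chern connection for $\tau\in[1,2]$. Write $\Box=\p_t-\Delta$ and $\Psi=|\nabla h|^2$. Since $\Box\psi=-n$, the Bochner formulas give
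$$\Box|h|^2=Nn|h|^2-\Psi,\qquad\Box\Psi\leqslant C(1+|\Ric|)\Psi-\frac{|\p\Psi|^2}{2\Psi}.$$
Since $\Box R=|\Ric|^2$ and $R$ is bounded, $\Psi_1=\Psi/\sqrt{R+C}$ satisfies $\Box\Psi_1\leqslant C\Psi_1-|\p\Psi_1|^2/(3\Psi_1)$. Bamler and Q.~Zhang \cite[Theorem 1.3]{bz} provide cutoff functions $\chi$ on parabolic cylinders of a fixed size, with $|\nabla\chi|+|\Box\chi|\leqslant C$. On such a cylinder $|h|$ is bounded, because $\p_t\psi$ is. The maximum principle for $\chi^2\Psi_1+C'|h|^2$ then bounds $\Psi$.

Hence the squared weighted norm of $h_i$ converges to $e^{-Nf}$ locally uniformly, also near the singular set. The sections $\sigma_i/h_i$ are the required lifts.
\end{proof}

\step{Degeneration}

The next proof follows Donaldson and Sun \cite{ds} and Chen, Sun and Wang \cite{csw}. A degeneration of this kind was predicted for general singularities by Sun and J.~Zhang \cite{sz}.

\begin{prop}\label{degen}
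There is a function $d:P_k\setminus0\to[0,\infty)$, additive on products, such that the sets $\{d\geqslant x\}\cup\{0\}$ filter $P_k$ by submodules, and the following hold.
\begin{enumerate}
\item[(a)] $\gr P_k$ and $Q_k$ have the same dimension in every degree, and $d\geqslant1$ on $\mathfrak m$.
\item[(b)] Each $\sigma\in P_k$ is a finite sum $\sum h_l\sigma_l$ with $\sigma_l\in P_k$, $h_l\in P_0$ and $d(h_l)\geqslant d(\sigma)-\lambda k-C$, where $C$ is independent of $k$ and $\sigma$.
\item[(c)] If finitely many homogeneous elements of $Q_1$ have no common zero on $M$, then there are elements of $P_1$ of the same degrees with no common zero on $F$.
\item[(d)] Given $\epsilon,\Lambda>0$, for all large $k$, inequality (\ref{stab}) holds for every valuation at a point of $F$ and all $\sigma_a\in P_k$ of degree at most $\Lambda k$ with linearly independent initial forms.
\item[(e)] Let $\lambda_0$ be the minimum of $d(\sigma)/k$ over $\sigma\in P_k$, $k\geqslant1$, and put $\xi(\sigma)=d(\sigma)-\lambda_0k$. For any finitely many sections $\sigma_a$, there is a valuation $v$ at some point of $F$ with $A(v)\leqslant n-\lambda_0$ and $v(\sigma_a)\geqslant\xi(\sigma_a)$ for all $a$.
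\end{enumerate}
\end{prop}

\begin{proof}
Let $B_s$ be the component of $\{f_s<\Lambda_0\}$ containing $x_0$. By (\ref{js}), we can choose $\Lambda_0$ and then a step $s_*$ so large that $F\subset B_{s+s_*}\subset B_s\cap\{f_s<\Lambda_0/2\}$ for large $s$. We also take $\Lambda_0>\sup\tau R$. The sets $B_s$ shrink to $F$. From now on $s$ is a multiple of $s_*$; this does not change the possible limits $M$.

Fix $k$. Let $H_s$ be the Hilbert space of holomorphic sections of $L^k$ on $B_s$ with norm $\|\sigma\|_s^2=\int_{B_s}|\sigma|_{\omega_t}^2\hw_s^n$, and let $r_s:H_s\to H_{s+s_*}$ be the restriction. On a limit, homogeneous sections on $\{f<\Lambda_0\}$ extend to $M$ by the flow of $\zeta$. They give an orthogonal basis in which the corresponding operator is diagonal, with entries $e^{-s_*d/2}$. By Moser iteration, bounded sequences in $H_{s_i}$ subconverge in norm after restriction. With Lemma \ref{lift}, this shows that the singular values of $r_{s_i}$ and of $r_{s_i+s_*}$ converge to these entries, and that the singular subspaces converge too. So the successive differences of the $j$-th singular value of $r_s$ tend to zero, and its set of limit points is an interval. By Lemma \ref{lim}(5) the interval is a point. Thus the list of degrees is the same for all limits.

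Let $D$ be a number not in the list, and let $N$ be the number of degrees below $D$. Let $E_s\subset H_s$ be spanned by the first $N$ singular vectors. With respect to $E_s\oplus E_s^\perp$, the operator $r_s$ is block diagonal up to $o(1)$. The first block has singular values above $e^{-s_*D/2}$ and the second has norm below it, with a uniform gap.

Hence vectors in the cone $\|\sigma_E\|\geqslant\|\sigma_{E^\perp}\|$ stay in it, become asymptotic to $E_s$, and decay more slowly than $e^{-sD/2}$. The vectors that never enter the cone decay faster. They form a graph over $E_s^\perp$ with slope $o(1)$, obtained as the limit of the preimages of $E_{s'}^\perp$ as $s'\to\infty$. Therefore
$$d(\sigma)=-\lim_{s\to\infty}s^{-1}\log\|\sigma\|_s^2$$
exists for $\sigma\in P_k$, it is in the list or infinite, and $\{d>D\}$ has codimension $N$. If $d(\sigma)<\infty$, then $\sigma/\|\sigma\|_s$ is uniformly bounded on $B_s$ and subconverges to homogeneous sections of degree $d(\sigma)$. As $Q$ is a domain, $d$ is additive.

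Now fix a sequence converging to our $M$. Represent each graded piece of $\gr P$ by a subspace of $P$, and pass to limits of its orthonormal bases. This gives graded linear isomorphisms $\iota_i:\gr P\to Q$ under which the multiplication of $\gr P$ converges to that of $Q$, degree by degree. Surjectivity is an open condition, so $\gr P$ is generated in the same finitely many bidegrees $(k,d)$ as $Q$.

Functions of positive degree vanish on $F$, and the degree zero part of $Q_0$ is $\mathbb C$. So $\mathfrak m=\{d>0\}$. Let $\mathcal C={\rm Specan}\,P$, a normal germ of dimension $n+1$ at its vertex. Its completed local ring is a domain. It surjects onto the completion of $P$ with respect to $d+k$, which also has dimension $n+1$. So these rings are equal. In particular $d$ is finite, and it defines the $\mathfrak m$-adic topology on each $P_k$.

(a) It remains to bound the degree of a nonconstant homogeneous function $h$ on $M$. Let $v$ be the order along a component of $\{h=0\}$. Counting multiples of powers of $h$ gives $\phi_v(x)\geqslant e^{-d(h)x}$. So $d(h)\geqslant1$ by Lemma \ref{lim}(2).

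(b) The ring $Q$ is finite over the algebra generated by $Q_0$ and the sections in Lemma \ref{lim}(4). So $Q_k$ is generated over $Q_0$ in degrees at most $\lambda k+C$. By openness the same holds for $\gr P_k$. Successive approximation and Krull's intersection theorem give (b).

(c) Call the elements $e_l$. Choose a large $j$ such that $Q_j=\sum e_lQ_{j-1}$ and $P_j$ generates $L^j$ along $F$. Since $\mathfrak mP_j\supset\{d>D\}$ for some $D$, lifts $\sigma_l$ of $\iota_i^{-1}e_l$ satisfy $P_j=\sum\sigma_lP_{j-1}+\mathfrak mP_j$ for large $i$. So they have no common zero on $F$.

(d) In each degree, order the $\sigma_a$ by decreasing value of $v$ and apply the Gram-Schmidt process to their images under $\iota_i$. This does not lower the values $v(\sigma_a)$. The resulting initial forms subconverge to independent homogeneous elements of $Q_k$. Give their divisors the coefficients $e^{-d(\sigma_a)/k}/((1+\epsilon)k^{n+1}W(1))$. By Lemma \ref{lim}(3), used with $\epsilon/2$, the sum $\Gamma$ is a klt boundary on $M$. Also $\Gamma\sim_{\mathbb R}cL$ with $c<1$. So the cone over $(M,\Gamma)$ is a klt pair on the Gorenstein variety ${\rm Spec}\,Q$ (see \cite[Section 3.1]{ko}).

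By inversion of adjunction, being Gorenstein and klt for a combination of Cartier divisors is open in flat families. We apply this twice. First, the $\iota_i$ turn a presentation of $Q$ into presentations of $\gr P$, which converge to it in the multigraded Hilbert scheme \cite{hs}. So for large $i$ the corresponding pair on ${\rm Spec}\,\gr P$ is klt at the vertex. Second, embed $\mathcal C$ by lifts of the generators, and replace the weights $d+k$ by nearby rational weights with the same initial ideal and the same initial forms of our sections. This gives a flat degeneration of $\mathcal C$ to ${\rm Spec}\,\gr P$. So the pair on $\mathcal C$ is klt, and hence the pair on $X$ is klt near $F$. This is (\ref{stab}).

(e) The minimum $\lambda_0$ exists by finite generation. On $B_s$ each section satisfies $|\sigma|^2_{\omega_t}\leqslant\tau^{d(\sigma)-o(1)}$. For a section attaining $\lambda_0$, the reverse inequality holds on a subset $B_s'$ of $\hw_s$-volume at least $c>0$. Recall that $|\sigma|^2_{\omega_t}=|\sigma|^2_{\omega_0}(\omega_t^n/\omega_0^n)^k$. Applying this to that section, and to generators of a power of $L$, gives $\omega_t^n/\omega_0^n=\tau^{\lambda_0+o(1)}$ on $B_s'$. Hence
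$${\rm Vol}_{\omega_0}B'_s\geqslant\tau^{n-\lambda_0+o(1)},\qquad|\sigma_a|^2_{\omega_0}\leqslant\tau^{\xi(\sigma_a)-o(1)}\ \text{ on }B_s'.$$
Put $\varphi=\max\xi(\sigma_a)^{-1}\log|\sigma_a|^2_{\omega_0}$, the maximum being over the $a$ with $\xi(\sigma_a)>0$. Then $e^{-c\varphi}$ is not integrable near $F$ for $c>n-\lambda_0$. So the integrability threshold of $\varphi$ is at most $n-\lambda_0$ at some point of $F$. This threshold is computed by a monomial valuation on a log resolution of $\prod\sigma_a$, which is the required $v$.
\end{proof}

\section{Base Points of $-K_X$}\label{sec:bp}

Fix a large integer $k$. For a finite dimensional $V\subset P_j$ and a valuation $v$, let $Z_v(V)=\sum_ae^{-v(\sigma_a)/k}$, where $\sigma_a$ is a basis compatible with $v$. This is the minimum of the sum over all bases, and it increases with $V$. For $q\in F$ put
$$h_q(V)=\inf_{v\ \text{at}\ q}\big(A(v)+\log Z_v(V)\big).$$
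This is a finite dimensional version of the weighted volume in \cite{sz}. To our knowledge, minimizing such a functional in order to find adjoint sections is also the strategy of the proof of Fujita's freeness conjecture \cite{oa}; we use no result from there. The specialization from general points goes back to Angehrn and Siu \cite{as}.

\begin{prop}\label{bp}
Suppose all sections in $P_1$ vanish at $q\in F$. Then for all large $k$ there are $j\in[k,2k)$ and a finite dimensional $V\subset P_j$ with
$$h_q(V)\geqslant\log\big(1.9\,k^ne^nW(1)\big).$$
\end{prop}

The proof takes the rest of this section. Since $L=K_X+2L$, the hypothesis and Nadel's vanishing theorem give:

\medskip\noindent
(N) {\it If $c<2$, no plurisubharmonic weight on $cL$ near $F$ has $q$ as an isolated zero of its multiplier ideal.}

\step{The Starting Space}

Fix a small $\epsilon>0$ and let $j_0=\lfloor(1-\epsilon)k\rfloor$. Let $V^*$ be a complement of $\{d>\Lambda j_0\}$ in $P_{j_0}$. Given $v$, take a basis of $V^*$ compatible with both $d$ and $v$, and let $p_a$ be the probability vector proportional to $e^{-d(\sigma_a)/j_0}$. For large $\Lambda$ and $k$, Proposition \ref{degen}(d) gives $\sum p_av(\sigma_a)\leqslant kA(v)$. Jensen's inequality then gives $A(v)+\log Z_v(V^*)\geqslant-\sum p_a\log p_a$. Since $W'(1)=0$, the mean $\sum p_ad(\sigma_a)/j_0$ is close to $n$. Thus
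\begin{equation}\label{start}
h_q(V^*)\geqslant\log\big(k^ne^nW(1)\big)-C\epsilon .
\end{equation}

Enlarge $V^*$ to a space $V_{j_0}$ by adding the sections $\rho y^i$ for $0\leqslant i\leqslant 2k^ne^nW(1)$. Here $\rho(q)\neq0$, and $y$ runs over generators of $\mathfrak m$. Fix a finite dimensional $H\subset P_{m_0}$ that embeds $F$ in projective space. Fix a large multiple $m=lm_0$, independent of $k$, and define $V_{j+m}=V_j\cdot H^l$. Multiplication by a section not vanishing at $q$ shows that $h_q(V_j)$ is nondecreasing in $j$. So we may assume $h_q(V_j)<\log(1.9\,k^ne^nW(1))$ for all $j<2k$. We claim that for $j_0<j<2k$,
\begin{equation}\label{grow}
h_q(V_j)\geqslant h_q(V_{j-m})+\log\Big(1+\frac{m-C}{k\max(3/2,\,2j/k-2)+1}\Big),
\end{equation}
where $C$ depends only on $n$ and $m_0$. As $k\to\infty$, these increments add up to at least
$$\Big(1-\frac Cm\Big)\int_1^2\frac{dt}{\max(3/2,\,2t-2)}=\Big(1-\frac Cm\Big)\log\sqrt{4e/3}.$$
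Since $\sqrt{4e/3}>1.903$, the proposition follows from (\ref{start}) and (\ref{grow}). To prove (\ref{grow}), write $V=V_j$ and $t=j/k<2$.

\step{The Minimizer}

For a basis $\sigma_a$ of $V$ and a real vector $x=(x_a)$, let $\ell(x)$ be the least value of $A(v)$ over valuations at $q$ with $v(\sigma_a)\geqslant kx_a$ for all $a$. It is the integrability threshold at $q$ of $\max_{x_a>0}(kx_a)^{-1}\log|\sigma_a|^2$, and it is attained by a monomial valuation on a log resolution of $\prod\sigma_a$. Moreover,
\begin{equation}\label{supp}
\ell(x)=\max\Big\{\sum p_ax_a:\ p_a\geqslant0,\ \ \Gamma_p=\frac1k\sum p_a\,{\rm div}\,\sigma_a\text{ is lc at }q\Big\}.
\end{equation}
The inequality $\geqslant$ is clear. The other follows from the summation formula $\mathcal J((\sum\mathfrak a_a)^c)=\sum_{\sum c_a=c}\mathcal J(\prod\mathfrak a_a^{c_a})$ of \cite{ta,jm}, applied to powers of the $\sigma_a$. (The analytic case reduces to the algebraic one by truncating Taylor series.)

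Let $v_i$ be valuations at points $q_i\to q$ with $A(v_i)+\log Z_{v_i}(V)$ bounded above. Since $Z_{v_i}(V)\geqslant1$, the $A(v_i)$ are bounded. So are the values of $v_i$ on $V\setminus0$, because $v_i\leqslant A(v_i)\,{\rm mult}_{q_i}$. Pass to a limit of compatible orthonormal bases and of their values. The semicontinuity theorem of Demailly and Koll\'ar \cite{dk} gives a valuation $u$ at $q$ with
\begin{equation}\label{lsc}
A(u)+\log Z_u(V)\leqslant\liminf_i\big(A(v_i)+\log Z_{v_i}(V)\big).
\end{equation}
In particular $h_q(V)$ is attained by some $u$ that is monomial on a log resolution over a neighborhood of $F$.

Take any basis compatible with $u$, and put $x_a=u(\sigma_a)/k$ and $p_a=e^{-x_a}/Z_u(V)$. Then $x$ minimizes $\ell(x)+\log\sum e^{-x_a}$, so $p$ is a subgradient of the support function (\ref{supp}). Hence
\begin{equation}\label{lc}
\Gamma_p\text{ is lc at }q,\qquad u(\Gamma_p)=A(u),\qquad\Gamma_p\sim_{\mathbb R}tL .
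\end{equation}

Let $\Sigma\ni q$ be the center of $u$ and $b=\dim\Sigma$. We have $\Sigma\subset F$. Otherwise some generator $y$ is nonconstant on $\Sigma$, and the added sections give $Z_u(V)\geqslant2k^ne^nW(1)$. Also $b\geqslant1$. Otherwise take $(1-\epsilon')\Gamma_p$ and add a small weight with an isolated logarithmic pole at $q$; for very small $\epsilon'$ this contradicts (N).

\step{Vanishing Orders along the Center}

Consider a general point of the stratum defining $u$, lying over a general point $q'\in\Sigma$. Choose coordinates $(z',z,z'')$ there. The $z'$ define the stratum and carry the positive weights of $u$. The $z=(z_1,\dots,z_b)$ come from $X$ and are coordinates on $\Sigma$. Order monomials first by $u$-weight, then by degree in $z$, then by total degree, then lexicographically. The leading monomial of a section is its smallest one.

Take an orthonormal basis $\sigma_a$ of $V$ with distinct leading monomials. It is compatible with $u$. Let $\beta_a\in\mathbb N^b$ be the $z$-exponent of the leading monomial, and put $\bar\beta=k^{-1}\sum p_a|\beta_a|$. We claim that for some such point
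\begin{equation}\label{beta}
\bar\beta\leqslant b\ \text{ if }b\geqslant2,\qquad\bar\beta\leqslant t-1\ \text{ if }b=1 .
\end{equation}

Suppose not, and take such points over $q_i\to q$. Truncate the $|\beta_a|$ at a large constant and pass to a subsequence. We get numbers $o_a\leqslant|\beta_a|$, independent of $i$, whose mean $\bar o=k^{-1}\sum p_ao_a$ still violates (\ref{beta}). Let $u_i$ be the monomial valuation obtained from $u$ by giving each of $z_1,\dots,z_b$ the weight $\eta$. It is centered at $q_i$. The $u$-weights of monomials form a discrete set, so for small $\eta$ independent of $i$,
$$A(u_i)=A(u)+b\eta,\qquad u_i(\sigma_a)\geqslant u(\sigma_a)+\eta o_a .$$
If $b\geqslant2$, then $\bar o>b$. So $A(u_i)+\log Z_{u_i}(V)$ is smaller than $h_q(V)$ by a fixed amount, contradicting (\ref{lsc}).

If $b=1$, choose $0<c<2-t$ with $\bar o+c>1$. Fix a large $m'$ and sections $\theta_\alpha\in P_{m'}$ generating $I_\Sigma\otimes L^{m'}$. Since $L\cdot\Sigma\geqslant1$, there are $\rho_i\in P_{m'}$ whose restrictions to $\Sigma$ vanish at $q_i$ to order at least $m'-C(\Sigma)$. We take them of unit length in a fixed complement of the sections vanishing on $\Sigma$. Consider the weights
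$$\frac{1-\epsilon'}k\sum p_a\log|\sigma_a|^2+\frac c{m'}\log\Big(|\rho_i|^2+\sum|\theta_\alpha|^2\Big).$$
By (\ref{lc}), their $u_i$-value exceeds $A(u_i)$ when $\epsilon'\ll\eta\ll1/m'\ll1$. So their multiplier ideals vanish at $q_i$. By \cite{dk}, the multiplier ideal of a limit weight vanishes at $q$. The limit basis is still compatible with $u$, so the first term is klt near $q$ by (\ref{lc}). The second term has only isolated poles. This contradicts (N) and proves (\ref{beta}).

\step{Growth}

The leading monomial of a section that does not vanish on $\Sigma$ involves only $z$. The exponents obtained in this way from $H^b$ include $\{0,1\}^b$. Let $I\subset\mathbb N^b$ be the set obtained from $H^{l-b}$. As $L$ is a line bundle, $\Sigma$ has degree at least $m_0^b$ in the embedding given by $H$. Projecting it birationally onto a hypersurface and counting monomials gives
$$|I|=\dim H^{l-b}|_\Sigma\geqslant(m-C)^b/b!,\qquad C=C(n,m_0).$$

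Fix an exponent of $(z',z'')$. Let $J^-,J\subset\mathbb N^b$ be the $z$-exponents occurring with it among the leading monomials of $V_{j-m}$ and of $V$. Then $J\supset J^-+I+\{0,1\}^b$. Write $|J|=r^b/b!$. The Brunn-Minkowski inequality for unions of unit cubes gives
$$|J^-|\leqslant|J|\Big(1-\frac{m-C}r\Big)_+^b\leqslant|J|\,\frac r{r+b(m-C)} .$$
Among subsets of $\mathbb R_+^b$ of a given volume, the simplex minimizes the mean of the coordinate sum. So the mean of $|\beta|$ over $J$ is at least $\frac b{b+1}r-\frac b2$.

Now average over the exponents of $(z',z'')$, weighting each by its contribution to $Z_u(V)$. By (\ref{beta}), the mean $\bar r$ of $r$ satisfies
$$\frac{\bar r}b\leqslant\frac{b+1}{b^2}k\bar\beta+1\leqslant k\max(3/2,\,2t-2)+1 .$$
By concavity, $Z_u(V_{j-m})\leqslant Z_u(V)\,\bar r/(\bar r+b(m-C))$. Using $u$ as a competitor for $h_q(V_{j-m})$ gives (\ref{grow}). Proposition \ref{bp} is proved.

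\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec:pf}

We begin with Theorem \ref{th2}, and we may assume $\lambda_U\leqslant3/5$. Choose $M$ along times realizing the lower limit. Then $\lambda=\sup_{M_{reg}}R\leqslant\lambda_U\leqslant3/5$. Put
$$\delta=\lambda-\lambda_0,\qquad Z(t)=e^{\lambda_0(t-1)}\,W(t)/W(1).$$
By Lemma \ref{lim}, $\lambda_0$ and $\delta$ are nonnegative, $Z$ is log-concave, $Z(1)=1$ and $Z'(1)=\lambda_0$. For a graded space $N$ write
$$[N]=\frac{e^{-\lambda_0}}{k^nW(1)}\sum_Ne^{-\xi/k},\qquad\text{so that}\quad[Q_{\lfloor tk\rfloor}]=[\gr P_{\lfloor tk\rfloor}]\to Z(t).$$

We shall use the following monotonicity. For a homogeneous ideal $I\subset Q$ and $j\in\mathbb Z$, let $N_j$ be the space of sections of the sheaf on $M$ associated with $(Q/I)(j)$. It equals $(Q/I)_j$ for large $j$. A general combination of the sections in Lemma \ref{lim}(4) gives injections $N_j\to N_{j+m}$. These send the part with $\xi\leqslant x$ into the part with $\xi\leqslant x+\delta m$. Hence
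\begin{equation}\label{mono}
[N_j]\leqslant e^{\delta m/k}[N_{j+m}]\qquad(j\in\mathbb Z).
\end{equation}

\step{The First Section}

For each finite set of sections, the points of $F$ allowed in Proposition \ref{degen}(e) form a nonempty closed set. By compactness, one point $q_0$ works for all finite sets. Apply this to a basis of $V\subset P_j$ compatible with $d$, where $k\leqslant j<2k$. We get
$$e^{h_{q_0}(V)}\leqslant k^ne^nW(1)\,[\gr P_j]\leqslant k^ne^nW(1)\,(e^{\lambda_0}+o(1)).$$
Since $e^{3/5}<1.9$, Proposition \ref{bp} gives $\sigma_0\in P_1$ with $\sigma_0(q_0)\neq0$. By the choice of $q_0$, $\xi(\sigma_0)=0$.

So there is a homogeneous $e_0\in Q_1$ with $\xi(e_0)=0$. Its divisor $D_0$ is nonzero by Proposition \ref{degen}(c), because $L|_F$ is ample. For $I=(e_0)$, the functions $k[N_{\lfloor tk\rfloor}]$ converge weakly to $Z'(t)$ on $t>0$. By (\ref{mono}),
$$g_1(x)=e^{-\delta x}Z'(1-x)$$
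is nonnegative and nonincreasing on $[0,1)$, with $g_1(0)=\lambda_0$. Extend it to $x\geqslant1$ by its limit at $1$.

Let $v$ be the order along a component of $D_0$. The successive quotients of the spaces $H^0(kL-iD_0)$ embed in $N_{k-i}$. Using (\ref{mono}) again when $i\geqslant k$, we get $\phi_v(y)\geqslant1-\int_0^ye^{\delta x}g_1\,dx$. Integrate over $y\in[0,2]$ and use Lemma \ref{lim}(2):
\begin{equation}\label{one}
\int_0^2(2-x)e^{\delta x}g_1(x)\,dx\geqslant1 .
\end{equation}
Since $\lambda\leqslant3/5$, we have $(\lambda-\delta)e^{2\delta}\leqslant\lambda+\delta/4$. With the convexity of $e^{\delta x}$ this gives
\begin{equation}\label{two}
\lambda_0\int_0^2(2-x)e^{\delta x}dx\leqslant\frac23(\lambda-\delta)(2+e^{2\delta})\leqslant2\lambda-\frac76\delta .
\end{equation}
Comparing (\ref{one}) and (\ref{two}), we find $\delta\leqslant6/35<0.18$.

\step{The Second Section}

Apply Proposition \ref{degen}(e) to a finite set of functions that includes generators of $\mathfrak m$. The allowed points form the zero set $F'\subset F$ of the multiplier ideal $\mathcal J=\mathcal J((n-\lambda_0)\varphi)$, where now $\varphi$ is a plurisubharmonic function. As $\Phi$ is bimeromorphic, relative Nadel vanishing gives $R^1\Phi_*(K_X\otimes\mathcal J)=0$.

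Suppose $\sigma_0$ has no zero on $F'$. Then some section of $K_X$ near $F$ agrees with $\sigma_0^{-1}$ on $F'$. Its product with $\sigma_0$ is a holomorphic function, hence equal to $1$ on all of $F$. This is impossible, since $\sigma_0$ vanishes somewhere on $F$. So $F'$ meets $\{\sigma_0=0\}$. By compactness, there is $q_1\in F$ with $\sigma_0(q_1)=0$ that works for all finite sets of functions.

Filter $P_j$ by the spaces
$$\mathcal G^x=\sum_{i=0}^j\sigma_0^{j-i}\,\{\sigma\in P_i:\xi(\sigma)\geqslant x+\delta i\}.$$
By Proposition \ref{degen}(b), an element of $\mathcal G^x$ is a combination of sections with coefficients of degree at least $x-C$. Given $V\subset P_j$, take a basis compatible with $\mathcal G$, and choose a valuation at $q_1$ for the finitely many coefficients involved. To count the graded pieces of $\mathcal G$, lift bases of $\gr P_i/\sigma_0\,\gr P_{i-1}$ and multiply them by $\sigma_0^{j-i}$. For $k\leqslant j<2k$ this gives
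\begin{align*}
\frac{e^{h_{q_1}(V)}}{k^ne^nW(1)}&\leqslant e^{C/k}\sum_{i=0}^je^{\delta i/k}\big([\gr P_i]-[\gr P_{i-1}]\big)\\
&\leqslant e^\delta+\int_1^2e^{\delta t}Z'(t)\,dt+o(1)\leqslant e^\delta\Big(1+\lambda_0\int_0^1e^{\lambda x}dx\Big)+o(1).
\end{align*}
Here $P_{-1}=0$, and we used $Z'(t)\leqslant\lambda_0e^{\lambda_0(t-1)}$ for $t\geqslant1$. The main term is at most $e^\delta(1+1.371(0.6-\delta))$. This increases for $0\leqslant\delta\leqslant0.18$, and it is less than $1.89$ at $\delta=0.18$.

By Proposition \ref{bp}, there is $\sigma_1\in P_1$ with $\sigma_1(q_1)\neq0$. So no nonzero combination of $\sigma_0$ and $\sigma_1$ vanishes on $F$. Applying Proposition \ref{degen}(b) to high powers, each such combination has degree at most $\lambda$. Hence there is a homogeneous $e_1\in Q_1$, independent of $e_0$, of degree
$$\lambda_1=\lambda_0+w\leqslant\lambda,\qquad0\leqslant w\leqslant\delta .$$
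Let $D_1$ be its divisor.

\step{The Pencil Has No Base Point}

Suppose first that $D_i=G+D_i'$ with $G\neq0$, where $D_0'$ and $D_1'$ have no common component. Then $D_1'\neq0$, since otherwise $e_0/e_1$ would be a nonconstant function of degree $-w\leqslant0$. Put $N(i,j)=[H^0(kL-iG-jD_1')]$. Multiplication by $e_0/e_1$ does not raise degrees, and it embeds each successive quotient in $j$ into the preceding one. So $N(i,j)$ is convex in $j$, and
$$2N(i,i)\leqslant N(i,0)+N(i,2i)\leqslant N(i,0)+N(0,2i).$$
Lemma \ref{lim}(2), for components of $G$ and of $D_1'$, now gives
$$\limsup_k\ \frac1k\sum_{i\leqslant3k/2}N(i,i)\leqslant\frac12+\frac14 .$$
On the other hand, (\ref{mono}) for $I=(e_1)$ gives, for $y=i/k\leqslant3/2$,
$$N(i,i)\geqslant1-\lambda_1\int_0^ye^{(\lambda-\lambda_1)x}dx-o(1)\geqslant1-\lambda y-o(1).$$
Thus $\frac32-\frac98\lambda\leqslant\frac34$, that is, $\lambda\geqslant2/3$. This is a contradiction.

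So $e_0,e_1$ is a regular sequence in the normal ring $Q$. For $I=(e_0,e_1)$, the functions $k^2[N_{\lfloor tk\rfloor}]$ converge weakly to $Z''+wZ'$. As before,
$$g_2(x)=e^{-\delta x}(Z''+wZ')(1-x)$$
is nonnegative and nonincreasing on $[0,1)$, and we extend it by its limit at $1$. Put $\gamma=\int_0^1g_2$. Since $w\leqslant\delta$, we have $g_2\leqslant-g_1'$ on $[0,1)$. Hence $g_1(x)\leqslant\lambda_0-\gamma\min(x,1)$, and (\ref{one}), (\ref{two}) give
\begin{equation}\label{three}
2\lambda\geqslant1+\frac76(\delta+\gamma).
\end{equation}

Suppose now that $D_0$ meets $D_1$. We use a count in the style of K.~Fujita \cite{fu}. At a general point of a component of $D_0\cap D_1$, which has codimension two, the klt variety $M$ has a quotient singularity. Blowing up this component on the smooth local cover gives an invariant divisorial valuation with $A(v)=2$ and $v(e_0),v(e_1)\geqslant1$. The module $I^i/I^{i+1}$ is free of rank $i+1$ over $Q/I$, with generators satisfying $\xi\geqslant0$. So $\phi_v(y)\geqslant1-\int_0^yxe^{\delta x}g_2\,dx$. Integrating over $[0,3]$ and using Lemma \ref{lim}(2),
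$$1\leqslant\int_0^3(3-x)\,x\,e^{\delta x}g_2(x)\,dx\leqslant\frac92e^{3\delta}\gamma .$$
For the second inequality, use Chebyshev's integral inequality on $[0,1]$ and $g_2\leqslant\gamma$ on $[1,3]$. Thus $\delta+\gamma\geqslant\delta+\frac29(1-3\delta)\geqslant\frac29$. Now (\ref{three}) gives $\lambda\geqslant17/27>3/5$, again a contradiction.

So $e_0$ and $e_1$ have no common zero, and $Z''+wZ'=0$.

\step{The Contraction}

By Proposition \ref{degen}(c), we may choose $\sigma_0,\sigma_1\in P_1$ anew, of degrees $\lambda_0,\lambda_1$, with no common zero on $F$. They define a finite surjective map $F\to\mathbb P^1$. Let $D$ be any member of the pencil. Grauert-Riemenschneider vanishing, $R^1\Phi_*K_X=0$, shows that $\mathcal O_Y\to\Phi_*\mathcal O_D$ is onto. So the finite map $D\to Y$ is a closed embedding, and $D$ meets the scheme-theoretic fiber in one reduced point. Hence the scheme-theoretic fiber maps isomorphically onto $\mathbb P^1$, and $L\cdot F=1$.

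The conormal bundle of $F$ is generated by $\mathfrak m$ and has degree one. So the normal bundle is $\mathcal O(-1)\oplus\mathcal O^{n-2}$. The deformations of $F$ are unobstructed, and they sweep out a smooth hypersurface $E$, which is a $\mathbb P^1$-bundle with $E\cdot F=-1$. By Fujiki and Nakano \cite{fn}, $E$ blows down to a submanifold of codimension two in a manifold. This manifold is finite and bimeromorphic over the normal space $Y$, so it equals $Y$ near $\Phi(F)$. This proves the second assertion of Theorem \ref{th2}.

\step{The Constant}

Near $F$, $K_X$ has a section with divisor $E$. Let $y\in P_0$ be its product with $\sigma_0$, and let $y_3,\dots,y_n\in\mathfrak m$ be coordinates along $\Phi(E)$. The divisor of $y\,\sigma_1y_3\cdots y_n$ has simple normal crossings along $F$. So Proposition \ref{degen}(a),(e) gives $d(y)+w+(n-2)\leqslant n-\lambda_0$, that is,
$$d(y)\leqslant2-\lambda_1 .$$
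Since $Z''+wZ'=0$, we have $Z'(1-x)=\lambda_0e^{wx}\leqslant(\lambda_1-w)e^w\leqslant\lambda_1$ for $0\leqslant x<1$. So $Z(1-x)\geqslant1-\lambda_1x$. As $Q/(e_0)$ has dimension $n$, we also have $[Q_0]\to Z(0^+)\geqslant1-\lambda_1$.

Filter $P_k$ by the spaces $\sigma_0^iP_{k-i}$ for $i\leqslant k$ and $\sigma_0^ky^{i-k}P_0$ for $i\geqslant k$. The $i$-th space vanishes to order at least $i$ along $\{\sigma_0=0\}$. Apply Proposition \ref{degen}(d) to this order of vanishing and a compatible basis. Letting $k\to\infty$, then $\Lambda\to\infty$ and $\epsilon\to0$, we get
$$1\geqslant\int_0^1Z(1-x)\,dx+Z(0^+)\int_0^\infty e^{-d(y)x}dx\geqslant1-\frac{\lambda_1}2+\frac{1-\lambda_1}{2-\lambda_1}.$$
This says $\lambda_1^2-4\lambda_1+2\leqslant0$. So $\lambda_U\geqslant\lambda_1\geqslant2-\sqrt2$, and Theorem \ref{th2} is proved.

If the volume tends to zero, it is a polynomial in $t$ with a zero of some order $\kappa\geqslant1$ at $T$. The average of $R$ is minus its logarithmic derivative, so $\liminf\tau\max R\geqslant\kappa\geqslant1$. This proves the inequality in Theorem \ref{th1}.

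\step{Sharpness}

Let $X$ be a complex $2$-torus blown up at a point, with exceptional curve $F$. Any flow on $X$ contracts $F$ in finite time, and its curvature stays locally bounded away from $F$ \cite{ct}. By \cite{chm} the singularity is of Type I, and the rescalings at $x_0\in F$ converge smoothly to the shrinker of Feldman, Ilmanen and Knopf \cite{fik}. In the moment coordinate $\phi\geqslant1$, this shrinker has $f=\sqrt2\phi+{\rm const}$ and
$$|\p\phi|^2=\theta=\frac\phi{\sqrt2}+1-\sqrt2+\frac{1-\sqrt2}{\sqrt2\,\phi},\qquad R=2-\sqrt2\Big(\theta'+\frac\theta\phi\Big)=\frac{2-\sqrt2}\phi .$$

Consider points $x_i\to F$ and times $s_i\to\infty$. If ${\rm dist}_{\hw_{s_i}}(x_0,x_i)$ is bounded, then $\limsup\tau R\leqslant2-\sqrt2$ along this sequence. If it tends to infinity, let $s_i'$ be the first time at which the rescaled distance reaches a fixed large number. Then $s_i'\to\infty$ and $s_i-s_i'\to\infty$. At the scale $s_i'$, the $x_i$ converge to a point off the zero section. Near that point the shrinker flow is smooth up to its singular time. So Perelman's pseudolocality theorem gives $\tau R\leqslant Ce^{s_i'-s_i}\to0$ at $(x_i,s_i)$.

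Hence $\tau\max R\to2-\sqrt2$. Products with flat tori give examples in every dimension $n\geqslant2$. Theorem \ref{th1} is proved.

\section{Further Remarks}\label{sec:rem}

\begin{itemize}
\item The constant is not a property of klt shrinkers. Apply the Calabi ansatz to $\mathcal O(-1,-2)\to\mathbb P^1\times\mathbb P^1$, with base class $(1+\phi,2\phi)$ for $\phi>0$, and with $f=\sqrt6\,\phi+{\rm const}$. The soliton equation for $\Theta=\phi(1+\phi)|\p\phi|^2$ is $\Theta'-\sqrt6\,\Theta=\phi-\phi^3$. It is solved by $\Theta=\phi^3/\sqrt6+\phi^2/2$. The completion is a shrinker on a threefold with a curve of $A_1$ singularities, and
$$R=\frac{3-\sqrt6}{1+\phi}\leqslant3-\sqrt6<2-\sqrt2 .$$

\item We do not claim that $3/5$ is the best threshold in Theorem \ref{th2}. It seems plausible that a fiber of dimension $b$ forces $\lambda_U\geqslant b/(b+1)$, but we have not proved this for $b\geqslant2$.
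\end{itemize}

\end{document}
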